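\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\MS}{\mathrm{SS}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Cyclic quantum dilogarithms and quantum modularity]{Cyclic quantum dilogarithms and quantum modularity of invariants of cusped $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

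\begin{document}

\begin{abstract}
We study the state sums of cyclic quantum dilogarithms on a geometric ideal triangulation of a cusped hyperbolic $3$-manifold, which include the $1$-loop invariants of Dimofte and Garoufalidis at roots of unity. We prove that their absolute values satisfy the generalized quantum modularity conjecture of Garoufalidis and Zagier to leading order, for every element of $SL_2(\Z)$ and every solution of the gluing equations, provided that degenerating shapes which satisfy the gluing equations in the limit have less volume than the manifold. The volume conjecture for these state sums is a special case. The hypothesis holds for the knots $4_1$, $5_2$, $6_1$, $(-2,3,7)$ and for all octahedral links. In place of an explicit deformation of contours, the proof uses a microlocal Morse lemma for a sheaf of integrands, and it finds the coefficient of the geometric saddle point by convexity.
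\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
R.M. Kashaev \cite{K1,K2} showed that quantum dilogarithms solve the pentagon equation, and traced this fact to the canonical element of a Heisenberg double. Such solutions give state sums on triangulations. S.M. Mihalache, S. Suzuki and Y. Terashima \cite{MST} obtained in this way an invariant of closed $3$-manifolds from involutory Hopf algebras, as a step towards invariants which also depend on a geometric input. For the cyclic quantum dilogarithm the input is a solution of Thurston's gluing equations. The resulting state sums are the quantum hyperbolic invariants of S. Baseilhac and R. Benedetti \cite{BB} and the closely related $1$-loop invariants at roots of unity of T. Dimofte and S. Garoufalidis \cite{DG}; see also \cite{GY}.

The central problem about these invariants is to recover hyperbolic geometry from them. By analogy with Kashaev's conjecture \cite{K3}, their exponential growth rate should be the volume. S. Garoufalidis and D. Zagier \cite{GZ}, extending \cite{Za}, made a much more precise conjecture which involves all roots of unity. Write $J(x;y)$ for the absolute value of the state sum at $e^{-2\pi\ii x}$ and at a solution $y$ of the gluing equations. To leading order, the conjecture says that
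\begin{align}\label{eq:intro}
J\Big(\frac{ax+b}{cx+d};y\Big)=e^{(x+d/c)\Vol(M)/2\pi}\big(\tau(a/c)\,J(x;y)+O(1/x)\big)
\end{align}
for $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Z)$ with $c>0$, as $x\to+\infty$ through rational numbers of bounded denominator. Here $\tau(a/c)$ is the absolute value of the $1$-loop invariant of the complete structure at $e^{2\pi\ii a/c}$.

We prove (\ref{eq:intro}) under a condition, called dominance, which concerns the gluing equations alone. It asks that shapes which degenerate, and satisfy the equations in the limit, have total volume less than $\Vol(M)$. We verify it for the three main examples $4_1$, $5_2$ and $(-2,3,7)$ of \cite{GZ}, for $6_1$, and for infinitely many links.

The proof has two parts. First, we organize all the integrands which can arise from the state sum into a sheaf, filtered by growth rate. Its microsupport is governed by the gluing equations, so that a theorem of D. Tamarkin \cite{Ta,GS} reduces the state sum to a multiple of one saddle point integral. No contour has to be exhibited, and the poles of the quantum dilogarithm are taken care of by the sheaf. Second, we compute the multiple by restricting the sheaf to the subspace on which the dihedral angles are those of the complete structure. The multiple turns out to be the state sum at $e^{-2\pi\ii x}$, and this is the source of modularity.

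To our knowledge, earlier proofs of statements of this kind construct contours for particular manifolds. The volume conjecture was proved for the quantum hyperbolic invariants of $4_1$ by S. Baseilhac and F. Ben Aribi \cite{BBA}, and for a related invariant of $4_1$ by F. Bonahon, H. Wong and T. Yang \cite{BWY}. For Kashaev's invariant of some small knots, see \cite{Oh,GZ,BD}. Two of our ideas have precedents. The principle that the coefficient of a saddle point is an intersection number goes back, in this subject, to E. Witten \cite{Wi}. The convexity along the subspace of fixed angles is the one used for state integrals in \cite{BGP,Wo}.

We do not prove (\ref{eq:intro}) for all cusped manifolds, since we do not know whether each of them has a dominant triangulation. We also do not treat Kashaev's invariant, which corresponds to the trivial connection.

Section \ref{sec:qd} collects the properties of quantum dilogarithms that we need. Section \ref{sec:ge} puts the gluing equations in a standard form and introduces dominance, and Section \ref{sec:inv} defines $J$. In Section \ref{sec:mt} we state the main theorem and reduce it to an integral formula, which is proved with sheaves in Section \ref{sec:sh}. In Section \ref{sec:pr} we deduce the volume conjecture and give examples.

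\section{Quantum dilogarithm}\label{sec:qd}
We write $\e(u)=e^{2\pi\ii u}$. For $k\in\Z$ we define $(z;q)_k$ by $(z;q)_0=1$ and $(z;q)_{k+1}=(1-q^kz)(z;q)_k$. For a root of unity $q$ of order $N$, the \textit{cyclic quantum dilogarithm} is
\begin{align*}
\mathcal D_q(z)=\prod_{k=1}^{N-1}(1-q^{-k}z)^k,\qquad\text{and}\qquad \frac{\mathcal D_q(qz)}{\mathcal D_q(z)}=\frac{1-z^N}{(1-qz)^N}.
\end{align*}

\subsection{Faddeev's function}
Let $D(z)=\Im\mathrm{Li}_2(z)+\arg(1-z)\log|z|$ be the Bloch--Wigner function. It is continuous on $\C\cup\{\infty\}$, it vanishes at $0,1,\infty$, and its maximum is $v_3=1.0149\ldots$.

Let $\Omega=\C\setminus((-\infty,0]\cup[1,\infty))$, and let $V$ be the holomorphic function on $\Omega$ which equals $\mathrm{Li}_2(\e(u))/2\pi\ii$ for $\Im u>0$. Then $V'(u)=-\log(1-\e(u))$. The function $U=\Re V$ extends continuously to $\C$, with $U(0)=0$, and
\begin{align}
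U(u+1)&=U(u)+2\pi\min(\Im u,0),\label{eq:Uper}\\
U(u)&=\frac{D(\e(u))}{2\pi}+\Im u\,\frac{\partial U}{\partial\Im u}\qquad(u\in\Omega).\label{eq:UD}
\end{align}

For $j>0$, Faddeev's quantum dilogarithm \cite{Fa} is the meromorphic function given for $-1/j<\Re t<1$ by
\begin{align*}
\psi_j(t)=\exp\int_{\R+\ii0}\frac{e^{(2t-1+1/j)\xi}}{4\xi\sinh\xi\,\sinh(\xi/j)}\,d\xi .
\end{align*}
The following facts are standard \cite{AK,Oh}. Its zeros and poles are real, and
\begin{align*}
\psi_j(t-1/j)=(1-\e(t))\psi_j(t),\qquad \psi_j(t)=(1-\e(jt))\psi_j(t+1).
\end{align*}
For bounded $\Re t$, we have $\psi_j(t)\to1$ as $\Im t\to+\infty$, and $\log|\psi_j(t)|=O(|\Im t|)$ as $\Im t\to-\infty$. As $j\to\infty$,
\begin{align}\label{eq:psi}
\psi_j(t)=\exp\Big(jV\Big(t+\frac1{2j}\Big)+O(1/j)\Big)
\end{align}
uniformly on compact subsets of $\Omega$. (This is usually stated for $0<\Re t<1$. It extends to $\Omega$ by the first functional equation and the midpoint rule.)

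\subsection{Modular version}\label{ssec:mod}
Fix $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Z)$ with $c>0$. Let $x$ be a large rational number with denominator $s$, and put
\begin{gather*}
j=cx+d,\qquad \kappa=j/c,\qquad N=sj,\\
q=\e(-\gamma x),\qquad \tilde q=\e(-x),\qquad \zeta=\e(-a/c).
\end{gather*}
These roots of unity have orders $N$, $s$, $c$, and $\gamma x=a/c-1/(cj)$. For a point $p=(m,u)$ of the group $\Z/c\times\C$ we put
\begin{align*}
z(p)=\e\Big(\frac{u-am}{c}\Big),\qquad X(p)=\e\Big(\frac{ju-m}{c}\Big).
\end{align*}
We have $z^N=X^s$. Translation by $T=(1,1/j)$ sends $(z,X)$ to $(qz,X)$, and translation by $\delta=(d,1)$ sends $(z,X)$ to $(z,\tilde q^{-1}X)$. The kernel of $X$ is $\Z T$, so the kernel of $X^s$ is $\Z T+\Z\delta$.

As in \cite{Di}, we combine $c$ copies of Faddeev's function:
\begin{align*}
\Psi(m,u)=\prod_{k=0}^{c-1}\psi_j(t_k),\qquad t_k=\frac{u-k/j+n_k}{c},
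\end{align*}
where $0\le n_k<c$ and $n_k\equiv a(k-m)\bmod c$. This function is holomorphic for $\Re u<1$. It is finite and non-zero if $\Im u\ne0$ or $0\le\Re u<1$. Part (4) below is a version of a formula of \cite{GK}.

\begin{lem}\label{lem:Psi}
The function $\Psi$ has the following properties.
\begin{enumerate}
\item $\Psi(p+kT)=\Psi(p)/(qz;q)_k$ and $\Psi(p-k\delta)=(\tilde qX;\tilde q)_k\Psi(p)$ for $k\in\Z$.
\item Uniformly on compact subsets of $\Omega$, we have $\Psi=e^{\kappa V(u)}\Psi_0(1+O(1/\kappa))$, where $\Psi_0$ is holomorphic, independent of $x$, and $|\Psi_0|=|\mathcal D_\zeta(z)|^{1/c}|1-z^c|^{-1/2}$.
\item For each $\varepsilon>0$ we have $\Psi=O(e^{\varepsilon\kappa})$ on some neighborhood of $u=0$.
\item If $Y=z^N\ne1$, then
\begin{align*}
|\Psi|=\frac{|\mathcal D_q(z)|^{1/N}}{|\mathcal D_{\tilde q}(X)|^{1/s}}\,|1-Y|^{-\Re u/s}\exp\Big(-\frac{cD(Y)}{2\pi Ns}\Big).
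\end{align*}
\end{enumerate}
\end{lem}
\begin{proof}
(1) Translation by $-T$ replaces $(t_0,\dots,t_{c-1})$ by $(t_1,\dots,t_{c-1},t_0-1/j)$, and $\e(t_0)=z$. Translation by $\delta$ changes only the $t_k$ with $k\equiv m$. It adds $1$ to this $t_k$, for which $\e(jt_k)=X$. Now use the functional equations of $\psi_j$.

(2) By (\ref{eq:psi}), $\psi_j(t_k)=e^{jV((u+n_k)/c)}(1-\zeta^{-k}z)^{k/c-1/2}(1+O(1/j))$. The distribution relation for $\mathrm{Li}_2$ gives $\sum_kV((u+n_k)/c)=V(u)/c$.

(3) Let $|u|<\varepsilon'$ with $\varepsilon'$ small, and let $k=\lceil2\varepsilon'j\rceil$. By (1), $|\Psi(p)|\le3^k|\Psi(p+kT)|$. Apply (2) at $p+kT$ and use $U(0)=0$.

(4) Let $E$ be the logarithm of the ratio of the two sides. By (1) it is invariant under $T$ and $\delta$, so it is a smooth function of $Y\in\C\setminus\{0,1\}$. Locally, $2\pi N\Re u/c-\arg Y$ is constant and $D(Y)+\arg Y\log|1-Y|$ is harmonic. Hence $E$ is harmonic. Taking $p$ near $0$, we see that $E$ is bounded near $Y=1$. It tends to $0$ as $Y\to0$, and it is $O(\log|Y|)$ as $Y\to\infty$. By Liouville's theorem, $E=0$.
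\end{proof}

\section{Gluing equations}\label{sec:ge}
\subsection{Nahm datum}
Let $1\le n\le r$, and let $Q$ be a symmetric integer matrix of size $r$. We denote the standard basis of $\Z^r$ by $\epsilon_i$, and write $z^k=\prod_i z_i^{k_i}$. Consider the equations
\begin{align}\label{eq:nahm}
(-1)^{Q_{ii}}z^{Q\epsilon_i}=\begin{cases}1-z_i&(i\le n),\\ 1&(i>n),\end{cases}
\end{align}
for $z\in(\C\setminus\{0,1\})^n\times(\C^*)^{r-n}$, and put $\Vol(z)=\sum_{i\le n}D(z_i)$. An \textit{approximate solution} is a sequence of such points along which the ratio of the two sides of each equation tends to $1$.

\begin{defi}
A \textit{Nahm datum} $(Q,w)$ consists of $n$ and $Q$ as above and a solution $w$ of (\ref{eq:nahm}) such that $\Im w_i>0$ for $i\le n$ and
\begin{align*}
\Delta:=\det\Big(Q+\mathrm{diag}\Big(\frac{w_1}{1-w_1},\dots,\frac{w_n}{1-w_n},0,\dots,0\Big)\Big)\prod_{i\le n}(1-w_i)\ne0 .
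\end{align*}
It is \textit{dominant} if every approximate solution with $\liminf\Vol(z)\ge\Vol(w)$ converges to $w$.
\end{defi}

Using principal logarithms, we define $\nu\in\Z^r$ by
\begin{align}\label{eq:nu}
Q\log w-\pi\ii\nu=(\log(1-w_1),\dots,\log(1-w_n),0,\dots,0).
\end{align}
Note that $\nu_i\equiv Q_{ii}\bmod2$.

\subsection{Geometric triangulation}\label{ssec:geo}
Let $M$ be an oriented cusped hyperbolic $3$-manifold of finite volume, with a geometric ideal triangulation whose shapes are $Z_1,\dots,Z_n$, where $\Im Z_i>0$. Such a triangulation exists by a recent theorem of H. Ge \cite{Ge}. Put $Z_i'=1/(1-Z_i)$ and $Z_i''=1-1/Z_i$, and choose an essential simple closed curve on each cusp. Each edge and each chosen curve gives a \textit{gluing equation} $Z^\alpha Z''^\beta=\pm1$. By \cite{NZ}, the vectors $(\alpha,\beta)$ span a Lagrangian sublattice of $\Z^{2n}$. Let $(A\,|\,B)$ be a matrix whose rows form a basis of it.

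\textit{We always assume that this sublattice is primitive.} This is the case if $B\in GL_n(\Z)$, as is assumed in \cite{DG}. By \cite[Theorem 4.2]{Ne}, it is also the case for every link complement in $S^3$ with its meridians.

\begin{lem}\label{lem:sign}
The sign in each gluing equation is $(-1)^{\alpha\cdot\beta}$.
\end{lem}
\begin{proof}
The equation comes from a closed normal curve in a cusp, and reads $Z^{G}Z'^{G'}Z''^{G''}=1$, where the exponents are signed numbers of arcs of the curve. Thus $\alpha=G-G'$, $\beta=G''-G'$, and the sign is $(-1)^{\sum G_i'}$. We have
\begin{align*}
\alpha\cdot\beta-\sum_iG_i'\equiv\sum_i(G_iG_i'+G_i'G_i''+G_i''G_i)\mod2 .
\end{align*}
Modulo $2$, the right hand side counts the pairs of arcs which lie in one tetrahedron and carry different shape parameters. An arc has its ends on two faces of its tetrahedron. Two arcs have one such face in common if their parameters differ, and zero or two otherwise. So we are counting the pairs of ends which lie on a common face. This number is even because faces are glued in pairs.
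\end{proof}

\begin{prop}\label{prop:datum}
There is a Nahm datum $(Q,w)$ with $w_i=1/\overline{Z_i}$ for $i\le n$, and hence with $\Vol(w)=\Vol(M)$, which has the following property. Along every approximate solution $z$, the shapes $1/\overline{z_1},\dots,1/\overline{z_n}$ satisfy the gluing equations in the limit, and each $z_i$ with $i>n$ is asymptotic to a fixed signed monomial in $z_1,1-z_1,\dots,z_n,1-z_n$. If $B\in GL_n(\Z)$, one can take $r=n$ and $Q=B^{-1}A$.
\end{prop}
\begin{proof}
For $(z,p)\in(\C^*)^{n}\times(\C^*)^n$, put $[\alpha,\beta]=(-1)^{\alpha\cdot\beta}z^\alpha p^\beta$. This expression is multiplicative on the primitive Lagrangian lattice $\Lambda$ spanned by the rows of $(-A\,|\,B)$. By Lemma \ref{lem:sign}, the gluing equations for the shapes $1/\overline{z_i}$ say that $[\alpha,\beta]=1$ at $(z,1-z)$ for all $(\alpha,\beta)\in\Lambda$.

For a symmetric integer matrix $S$ of size $n$, let $z^{[S]}$ have components $(-1)^{S_{ii}}z^{S\epsilon_i}$, and put $\phi_S(z,p)=(p/z^{[S]},1/z)$. Then $\phi_S^*[\alpha,\beta]=[-S\alpha-\beta,\alpha]$. These linear maps generate $Sp_{2n}(\Z)$ as a semigroup, and $Sp_{2n}(\Z)$ is transitive on primitive Lagrangian lattices. So there are $S_1,\dots,S_k$ such that the gluing equations say that the first component of $\phi_{S_k}\cdots\phi_{S_1}(z,1-z)$ is $1$. If $B$ is unimodular, we take $k=1$ and $S_1=B^{-1}A$.

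Let $Q$ be block tridiagonal, with diagonal blocks $S_1,\dots,S_k$ and identity matrices next to them. The equations (\ref{eq:nahm}) for $(z^{(1)},\dots,z^{(k)})$ say that $z^{(l+1)}$ is the first component of $\phi_{S_l}\cdots\phi_{S_1}(z^{(1)},1-z^{(1)})$ for $1\le l\le k$, where $z^{(k+1)}=1$. This defines $w$ and proves the assertion on approximate solutions.

Finally, suppose that a vector lies in the kernel of the matrix which defines $\Delta$. Pair with its conjugate and take imaginary parts. Since $\Im(w_i/(1-w_i))>0$, the first block of the vector vanishes, and then the other blocks vanish one after another. Hence $\Delta\neq0$.
\end{proof}

We call such a $(Q,w)$ a \textit{Nahm datum of the triangulation}.

\begin{prop}\label{prop:crit}
Suppose that $\limsup\sum_iD(Y_i)<\Vol(M)$ for every sequence of shapes $(Y_1,\dots,Y_n)$ which satisfies the gluing equations in the limit and in which some $Y_i$ tends to $0$, $1$ or $\infty$. Then every Nahm datum of the triangulation is dominant.
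\end{prop}
\begin{proof}
Take an approximate solution with $\liminf\Vol(z)\ge\Vol(M)$. By hypothesis, every limit point of the shapes $1/\overline{z_i}$ in $(\C\cup\{\infty\})^n$ is a non-degenerate solution of the gluing equations. It defines a representation $\pi_1M\to PSL_2(\C)$ of volume at least $\Vol(M)$. By volume rigidity \cite{Fr}, such a representation is conjugate to the holonomy of $M$. The ideal vertices are then developed to the fixed points of the cusp groups, so the limit shapes are the $Z_i$. The remaining coordinates converge by Proposition \ref{prop:datum}.
\end{proof}

\section{Invariant}\label{sec:inv}
Let $(Q,w)$ be a Nahm datum. For $k\in\Z^r$, put
\begin{align*}
a_k(q,z)=\frac{(-1)^{\nu\cdot k}\,q^{(k\cdot Qk+\nu\cdot k)/2}\,z^{Qk}}{\prod_{i\le n}(qz_i;q)_{k_i}} .
\end{align*}
The exponent of $q$ is an integer. Writing $q^kz=(q^{k_i}z_i)_i$, we have
\begin{align}\label{eq:cocycle}
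a_{k+l}(q,z)=a_k(q,z)\,a_l(q,q^kz).
\end{align}

Let $q$ be a root of unity of order $N$. Let $y$ be any solution of (\ref{eq:nahm}), and choose $\theta$ with $\theta_i^N=y_i$. Since $(-1)^{\nu_iN}q^{N(NQ_{ii}+\nu_i)/2}=(-1)^{Q_{ii}}$, we have $a_{N\epsilon_i}(q,\theta)=1$. Hence we may set
\begin{align*}
S(q,\theta)=\sum_{k\in(\Z/N)^r}a_k(q,\theta),\qquad W(q,\theta)=|\theta^\nu|^{1/2}\prod_{i\le n}|\mathcal D_q(\theta_i)|^{1/N}.
\end{align*}
Replacing $\theta_i$ by $q\theta_i$ divides $S$ by $a_{\epsilon_i}(q,\theta)$ and multiplies $W$ by $|a_{\epsilon_i}(q,\theta)|$. So the following number does not depend on the choice of $\theta$.

\begin{defi}
For a rational number $x$ with denominator $N$, put
\begin{align*}
J(x;y)=N^{-r/2}\,W(\e(-x),\theta)\,|S(\e(-x),\theta)|,\qquad \tau(x)=|\Delta|^{-1/2}J(x;w).
\end{align*}
\end{defi}

Suppose that $Q=B^{-1}A$. Then $S$ is the sum in \cite[Section 2.2]{DG}, where our $\theta_i$ is written $\theta_i^{-1}$ and our $\nu$ is written $B^{-1}\nu$. By complex conjugation, $\tau(x)$ is the absolute value of the $1$-loop invariant of \cite{DG} at the root of unity $\e(x)$ and the complete structure. We will not use any independence of the triangulation.

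\begin{ex}
For $x\in\Z$ we have $J(x;y)=|y^\nu|^{1/2}\ne0$.
\end{ex}

\begin{ex}
For $4_1$ we can take $Q=\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$ and $w_1=w_2=\e(1/6)$. Then $\nu=(1,1)$, $|\Delta|=\sqrt3$, and
\begin{align*}
S(q,\theta)=\sum_{k,l\in\Z/N}\frac{q^{(k+l)(k+l+1)/2}(-\theta_1\theta_2)^{k+l}}{(q\theta_1;q)_k\,(q\theta_2;q)_l}.
\end{align*}
\end{ex}

\section{Main theorem}\label{sec:mt}
\begin{thm}\label{mt}
Let $(Q,w)$ be a dominant Nahm datum, let $y$ be any solution of (\ref{eq:nahm}), and let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Z)$ with $c>0$. Then
\begin{align*}
J(\gamma x;y)=e^{(x+d/c)\Vol(w)/2\pi}\big(\tau(a/c)\,J(x;y)+O(1/x)\big)
\end{align*}
as $x\to+\infty$ through rational numbers of bounded denominator. In particular, (\ref{eq:intro}) holds for every triangulation which satisfies the hypothesis of Proposition \ref{prop:crit}.
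\end{thm}

We may fix the class of $x$ modulo $\Z$. We use the notation of Section \ref{ssec:mod}, so that $s$ and $\tilde q$ are fixed and $\kappa=x+d/c\to\infty$. From now on $p=(m,u)$ lies in $(\Z/c\times\C)^r$, and $z$, $X$, $kT$, $k\delta$ are understood componentwise. With $\xi=(u-am)/c$ and $\eta=(ju-m)/c$, put
\begin{align*}
G(p)=\e\Big(\frac{j\,u\cdot Qu-a\,m\cdot Qm}{2c}+\frac{\nu\cdot(\xi-\eta+m)}{2}\Big),\qquad F(p)=G(p)\prod_{i\le n}\Psi(p_i).
\end{align*}

\begin{lem}\label{lem:F}
The function $F$ is well defined, and for $k\in\Z^r$ we have
\begin{align*}
F(p+kT)=a_k(q,z)F(p),\qquad F(p-k\delta)=F(p)/a_k(\tilde q,X).
\end{align*}
\end{lem}
\begin{proof}
We compute the change in the argument of $\e$ in $G$ modulo $\Z$, using $Q_{ii}\equiv\nu_i\bmod 2$. When $m_i$ increases by $c$, the change is $\nu_i(a+1)(c+1)/2$, which is an integer because $a$ and $c$ are coprime. Under translation by $\epsilon_iT$ and by $-\epsilon_i\delta$, the changes are respectively
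\begin{align*}
(Q\xi)_i-\gamma x\,\frac{Q_{ii}+\nu_i}2+\frac{\nu_i}2,\qquad -(Q\eta)_i+x\,\frac{Q_{ii}+\nu_i}2+\frac{\nu_i(b+d+bd)}2 .
\end{align*}
The number $b+d+bd$ is odd. Now apply Lemma \ref{lem:Psi} (1) and (\ref{eq:cocycle}).
\end{proof}

Let $p_0=(0,c\log y/2\pi\ii N)$, $\theta=z(p_0)$ and $\tilde\theta=X(p_0)$. Then $\theta_i^N=\tilde\theta_i^s=y_i$, and $\tilde\theta$ is independent of $x$. Consider the potential
\begin{align*}
\Phi(u)=\pi\ii(u\cdot Qu-\nu\cdot u)+\sum_{i\le n}V(u_i).
\end{align*}
By (\ref{eq:nu}), it has a critical point at $u^0=\log w/2\pi\ii$. There we have
\begin{align*}
|\det\Phi''(u^0)|=(2\pi)^r|\Delta|\prod_{i\le n}|1-w_i|^{-1},\qquad \lambda_0:=\Re\Phi(u^0)=\frac{\Vol(w)}{2\pi},
\end{align*}
where the last equality follows from (\ref{eq:UD}). Let $\Gamma$ be a small $r$-dimensional disc of steepest descent through $u^0$. The following formula is the main step, and it will be proved in Section \ref{sec:sh}.

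\begin{prop}\label{prop:key}
If $(Q,w)$ is dominant, then there is $\lambda<\lambda_0$ such that
\begin{align*}
\kappa^{-r}F(p_0)\,S(q,\theta)=\pm S(\tilde q,\tilde\theta)\int_\Gamma\sum_{m\in(\Z/c)^r}F(m,u)\,du+O(e^{\kappa\lambda}).
\end{align*}
\end{prop}

\begin{proof}[Proof of Theorem \ref{mt}]
The $u$-coordinate of $p_0$ is $O(1/\kappa)$. Hence Lemma \ref{lem:Psi} (4) and the formula for $G$ give
\begin{align*}
|F(p_0)|=\frac{W(q,\theta)}{W(\tilde q,\tilde\theta)}\,(1+O(1/\kappa)).
\end{align*}

By Lemma \ref{lem:Psi} (2), near $u^0$ we have $F=e^{\kappa\Phi(u)}F_0(1+O(1/\kappa))$ with $F_0$ independent of $x$. Put $\vartheta=\e(u^0/c)$, so that $\vartheta_i^c=w_i$. Then
\begin{align*}
|F_0(0,u^0)|=W(\zeta,\vartheta)\prod_{i\le n}|1-w_i|^{-1/2}.
\end{align*}
Let $x\to\infty$ in the first identity of Lemma \ref{lem:F} at $p=(0,u^0)$. Since $u^0$ is critical, we obtain $F_0(m,u^0)=a_m(\zeta,\vartheta)F_0(0,u^0)$. Laplace's method now gives
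\begin{align*}
\Big|\int_\Gamma\sum_mF(m,u)\,du\Big|=(c/\kappa)^{r/2}e^{\kappa\lambda_0}\big(\tau(a/c)+O(1/\kappa)\big).
\end{align*}

Take absolute values in Proposition \ref{prop:key} and multiply by $\kappa^rN^{-r/2}W(\tilde q,\tilde\theta)$. Since $N=sc\kappa$, the theorem follows.
\end{proof}

\begin{rem}
Proposition \ref{prop:key} is an identity of complex numbers with an exponentially small error, so it also contains the phase and the higher order terms. We pass to absolute values because the $1$-loop invariant is defined only up to roots of unity.
\end{rem}

\section{Sheaf-theoretic approach}\label{sec:sh}
In this section we recall some facts on microsupports, express the state sum as the period of a cohomology class, and prove Proposition \ref{prop:key}.

\subsection{Microsupport}
All sheaves are sheaves of complex vector spaces. For a locally closed set $Y$, we write $\C_Y$ for the constant sheaf on $Y$ extended by zero. The microsupport $\MS(\cF)$ of a bounded complex of sheaves on a manifold is a closed conic subset of the cotangent bundle. We use the following results.
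\begin{description}
\item[S1] (\cite[Chapter V]{KS}) The microsupport of an extension or of a countable direct sum lies in the closure of the union of the microsupports, and $\MS(\cF\boxtimes\cF')\subset\MS(\cF)\times\MS(\cF')$. The covectors in $\MS(\cF)$ vanish on the fibers of a submersion if and only if the cohomology sheaves of $\cF$ are locally constant on these fibers.
\item[S2] (\cite[Proposition 5.3.3]{KS}) If $H$ is smooth, the non-zero covectors in $\MS(\C_{\{t>H(u)\}})$ are the positive multiples of $dH-dt$ at the points where $t=H(u)$.
\item[S3] (\cite[Corollary 3.5.5 and Proposition 5.2.3]{KS}) Let $C$ be a closed convex proper cone in a vector space. Suppose that $\cF$ is pulled back from the topology whose open sets are the open sets stable under adding $C$. Then every covector in $\MS(\cF)$ is non-positive on $C$.
\item[S4] (\cite{Ta}, \cite[Theorem 1.16]{GS}) Let $\pi$ be a linear map of real vector spaces. If $(e';\xi')\in\MS(R\pi_!\cF)$, then there are $(e_k;\xi_k)\in\MS(\cF)$ with $\pi(e_k)\to e'$ and $\xi_k\to\pi^*\xi'$.
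\end{description}
No properness is required in \textbf{S4}.

\subsection{Sheaf of integrands}
For $1\le i\le r$, let
\begin{align*}
\mathcal R_i=\C[X^{\pm1},(X^s-1)^{-1},(X^s-y_i)^{-1}].
\end{align*}
For $i\le n$, put $U_i=U$ and $L_i(u)=(\tilde qX;\tilde q)_{\lfloor u\rfloor}\C[X^{\pm1}]$, where $u\in\R$. For $i>n$, put $U_i=0$ and $L_i(u)=\C[X^{\pm1}]$. Note that $L_i(u)\subset L_i(u')$ for $u'\le u$. The \textit{height} of a non-zero $f\in\mathcal R_i$ at $u\in\C$ is
\begin{align*}
h_i(u,f)=\begin{cases}
U_i(u)-2\pi\,\mathrm{ord}_0(f)\Im u&(\Im u>0),\\
U_i(u)-2\pi\deg(f)\Im u&(\Im u<0),\\
U_i(u)&(u\in\R,\ f\in L_i(u)),\\
+\infty&(u\in\R,\ f\notin L_i(u)),
\end{cases}
\end{align*}
and $h_i(u,0)=-\infty$. For $f\neq0$, the height is finite on an open set of $u$ and continuous there.

For fixed $u$, the height of a sum is at most the maximum of the heights. The elements of height less than $+\infty$ have an \textit{orthogonal basis}, that is, a basis for which the height of each element is the largest height of a basis vector occurring in it. Indeed, their dimension is countable, and we can add vectors one at a time, choosing each of least height in its class modulo the previous ones.

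Let $g(u)=\Re\pi\ii(u\cdot Qu-\nu\cdot u)$ and $\mathcal R=\bigotimes_i\mathcal R_i$. We regard $\mathcal R$ as a ring of functions of $X_1,\dots,X_r$. The height of $f=f_1\otimes\dots\otimes f_r$ at $u\in\C^r$ is
\begin{align*}
h(u,f)=g(u)+\sum_ih_i(u_i,f_i).
\end{align*}
For a continuous function $\lambda$ on $\C^r$, let $\cG_\lambda$ be the subsheaf of the constant sheaf $\mathcal R$ whose stalk at $u$ is spanned by the products $f$ with $h(u,f)<\lambda(u)$. We define $\cG$ in the same way with $\lambda=+\infty$. For $f\in\mathcal R$, put
\begin{align*}
f^\flat(u)=\sum_{m\in(\Z/c)^r}f(X(m,u))\,F(m,u).
\end{align*}

\begin{lem}\label{lem:growth}
Let $\lambda\in\R$. If $f$ lies in the stalk of $\cG_\lambda$ at $u$, then on some neighborhood of $u$ the function $f^\flat$ is holomorphic for large $\kappa$ and is $O(e^{\kappa\lambda})$.
\end{lem}
\begin{proof}
We may assume that $f$ is a product. Locally, $G=O(e^{\kappa g})$ and $|X_i|=e^{-2\pi\kappa\Im u_i}$, which settles the factors with $i>n$. For $i\le n$ and $u_i\notin\R$, use Lemma \ref{lem:Psi} (2). For $u_i\in\R$ and $l=\lfloor u_i\rfloor$, the function $f_i(X_i)\Psi(p_i)$ is a Laurent polynomial in $X_i$ times $\Psi(p_i-l\delta)$. Then use Lemma \ref{lem:Psi} (2) or (3), and (\ref{eq:Uper}).
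\end{proof}

By (\ref{eq:cocycle}), the group $\Z^r$ acts on $\mathcal R$ by
\begin{align}\label{eq:action}
(l\cdot f)(X)=f(\tilde q^{\,l}X)/a_l(\tilde q,X).
\end{align}
We have $h(u+l,l\cdot f)=h(u,f)$, as one checks for $l=\epsilon_i$ using (\ref{eq:Uper}). Lemma \ref{lem:F} gives $(l\cdot f)^\flat(u+l)=f^\flat(u)$. Hence $\cG$, the sheaves $\cG_\lambda$ with $\lambda$ periodic, and the map $f\mapsto f^\flat$ descend to $\mathbb T=\C^r/\Z^r$.

\subsection{Reformulation of the state sum}
Let $\mathcal E^k$ be the sheaf on $\mathbb T$ associated with sequences, indexed by $x$, of currents of type $(r,k)$, modulo the sequences which are eventually zero. For $\lambda\in\R$, let $\mathcal E^k_\lambda$ be the subsheaf of sequences which are locally $O(e^{\kappa\lambda})$ as distributions. With $\bar\partial$, these are complexes of fine sheaves. By Lemma \ref{lem:growth}, $f\mapsto f^\flat du$ maps $\cG/\cG_\lambda$ to $\mathcal E^\bullet/\mathcal E_\lambda^\bullet$. Integration over $\mathbb T$ then defines a linear map
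\begin{align*}
\mathrm{per}\colon H^r_c(\mathbb T;\cG/\cG_\lambda)\to\{\text{sequences}\}/O(e^{\kappa\lambda}).
\end{align*}

We construct a class whose period is the state sum. On $\C^r$ we have $\cG=\cG^1\boxtimes\dots\boxtimes\cG^r$, where $\cG^i$ has stalk $\mathcal R_i$ off the real axis and $L_i(u)$ on it. Define $\widehat\cG^i\supset\cG^i$ by replacing $L_i(u)$ with $(X^s-y_i)^{-1}L_i(u)$. Since $y_i\ne1$ for $i\le n$, the residues of $f\,dX/X$ identify $\widehat\cG^i/\cG^i$ with the constant sheaf on $\R$ whose stalk is the space of functions on $\{X^s=y_i\}$. Thus the complex
\begin{align*}
\mathcal C=[\cG^1\to\widehat\cG^1]\boxtimes\dots\boxtimes[\cG^r\to\widehat\cG^r],
\end{align*}
placed in degrees $-r,\dots,0$, resolves the constant sheaf $\mathcal P$ on $\R^r$ whose stalk is the space of functions on $\{\tilde q^{\,l}\tilde\theta\mid l\in(\Z/s)^r\}$. It also projects to its lowest term $\cG[r]$.

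All of this is equivariant for (\ref{eq:action}), so we obtain a map $H^0(\mathbb T;\mathcal P)\to H^r_c(\mathbb T;\cG)$. By (\ref{eq:cocycle}), the function
\begin{align*}
\varphi(\tilde q^{\,l}\tilde\theta)=a_l(\tilde q,\tilde\theta)
\end{align*}
is invariant. Let $\sigma\in H^r_c(\mathbb T;\cG/\cG_\lambda)$ be the image of $\varphi$.

\begin{lem}\label{lem:per}
We have $\mathrm{per}(\sigma)=\pm\kappa^{-r}F(p_0)S(q,\theta)$.
\end{lem}
\begin{proof}
Send a section $\chi$ of $\mathcal P$ to the current which has mass $\kappa^{-r}\chi(X(p))F(p)$ at the $u$-coordinate of each $p\in p_0+\Z^rT+\Z^r\delta$. These points approach $\R^r$ as $\kappa\to\infty$, so we get a map of sheaves $\mathcal P\to\mathcal E^r$.

We claim that the maps $\mathcal C\to\mathcal P\to\mathcal E^\bullet[r]$ and $\mathcal C\to\cG[r]\to\mathcal E^\bullet[r]$ are homotopic up to sign. For $r=1$, the homotopy sends a section $f$ of $\widehat\cG^1$ to the locally integrable form $f^\flat du$, and the claim is Cauchy's formula together with $dX/X=2\pi\ii\kappa\,du$. In general, we take the tensor product of these homotopies for each $m$, multiply by the holomorphic function $G$, and sum over $m$. The result is expressed in terms of the functions $f(X)F$, so it is equivariant.

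Hence $\mathrm{per}(\sigma)$ is $\pm\kappa^{-r}$ times the sum of $\varphi(X(p))F(p)$ over the above points $p$ modulo $\Z^r\delta$. Representatives are $p_0+kT$ with $k\in(\Z/N)^r$. At these points $\varphi(X)=1$ and $F=a_k(q,\theta)F(p_0)$.
\end{proof}

\subsection{Morse lemma}
A \textit{branch} in the $i$-th variable is a germ of a function $\Re V(u-l)-2\pi k\Im u$ with $k,l\in\Z$ if $i\le n$, and of a function $-2\pi k\Im u$ if $i>n$. By (\ref{eq:Uper}), two branches at the same point differ by an integer multiple of $2\pi\Im u$. For $i\le n$ there are no branches at integers. A \textit{branch} on $\C^r$ is a germ $H=g+\sum_iH_i(u_i)$, where $H_i$ is a branch in the $i$-th variable.

Let $\rho$ be a smooth real function on $\mathbb T$. We call $\mu\in\R$ a \textit{critical level for $\rho$} if there is a sequence of points $u$, with branches $H$ at these points, along which $(H-\rho)(u)\to\mu$ and $d(H-\rho)(u)\to0$.

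\begin{prop}\label{prop:morse}
If there is no critical level for $\rho$ in $[\lambda,\infty)$, then
\begin{align*}
H^*_c(\mathbb T;\cG/\cG_{\lambda+\rho})=0.
\end{align*}
\end{prop}
\begin{proof}
\textbf{One variable.}
Let $\cF_i$ be the subsheaf of the constant sheaf $\mathcal R_i$ on $\C\times\R$ with stalk $\{f\mid h_i(u,f)<t\}$ at $(u,t)$. Call a covector \textit{horizontal} if its $dt$-component is zero. We claim that each non-horizontal covector in $\MS(\cF_i)$ is a positive multiple of $dH_i-dt$ at a point where $t=H_i(u)$, for some branch $H_i$.

First consider a small disc, which contains no integer if $i\le n$. Put $f_0=(\tilde qX;\tilde q)_l$ if $i\le n$ and the disc meets the interval $(l,l+1)$, and $f_0=1$ otherwise. Put $L=f_0\C[X^{\pm1}]$. On the disc, the heights of the elements $X^kf_0$ are branches $H_{i,k}$, and
\begin{align*}
\cF_i\cap L=\bigoplus_{k\in\Z}\C_{\{t>H_{i,k}(u)\}}.
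\end{align*}
Since $|dH_{i,k}|\to\infty$ locally uniformly as $|k|\to\infty$, this subsheaf satisfies the claim by \textbf{S1} and \textbf{S2}. The space $L$ is dense in $\mathcal R_i$ for the valuations at $0$ and at $\infty$. Hence $\cF_i/(\cF_i\cap L)$ is the constant sheaf $\mathcal R_i/L$ on $\{\Im u\ne0\}$, extended by zero. It does not depend on $t$, so its microsupport is horizontal.

Next let $i\le n$, and consider an integer point. For any $K>0$ there is a disc $B_K$ around it on which $\partial U/\partial\Re u=-\log|1-\e(u)|\ge K$. Since $L_i(u)$ grows as $u$ moves to the left, the open sets
\begin{align*}
O_f=\{(u,t)\in B_K\times\R\mid h_i(u,f)<t\}
\end{align*}
satisfy $(O_f+C)\cap(B_K\times\R)=O_f$, where $C$ is the cone generated by $(-1,-K)$ and $(0,1)$. So over $B_K$ the sheaf $\cF_i$ is the image of $\bigoplus_f\C_{O_f+C}\to\mathcal R_i$, to which \textbf{S3} applies. Thus a covector of $\MS(\cF_i)$ over the integer is non-positive on $(0,1)$, and on $(-1,-K)$ for every $K$. It is therefore horizontal, and the claim is proved.

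\textbf{Several variables.}
Let $\pi(u,t_1,\dots,t_r)=(u,\sum t_i)$. By using orthogonal bases, we see that the restriction of $\cF_1\boxtimes\dots\boxtimes\cF_r$ to a fiber of $\pi$ is a direct sum of constant sheaves on open simplices. Hence the inclusion into the constant sheaf $\mathcal R$ identifies $R\pi_!(\cF_1\boxtimes\dots\boxtimes\cF_r)[r-1]$ with the subsheaf of $\mathcal R$ spanned by the products with $\sum_i h_i(u_i,f_i)<t$.

Apply \textbf{S4} to a non-horizontal covector in the microsupport of this sheaf. In the resulting sequence, the $dt_i$-components have a common non-zero limit, so the differentials $dH_i$ are bounded. It follows that the limit of $u_i$ is not an integer for $i\le n$, and that only finitely many branches occur. We can therefore pass to the limit.

After the change of coordinate $t\mapsto t+g-\rho$, the conclusion is as follows. Let $\mathcal K$ be the sheaf on $\C^r\times\R$ spanned by the products with $h(u,f)-\rho(u)<t$. Then each non-horizontal covector in $\MS(\mathcal K)$ is a positive multiple of $d(H-\rho)-dt$ at a point where $t=(H-\rho)(u)$, for some branch $H$.

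\textbf{Vanishing.}
Apply \textbf{S4} to $\mathcal K$ and the projection $\C^r\times\R\to\R$. By hypothesis, the direct image has no non-zero covector in its microsupport over $[\lambda,\infty)$. So its cohomology sheaves are constant there, and
\begin{align*}
H^*_c(\C^r\times[\lambda,\infty);\mathcal K)=0.
\end{align*}

Now project to $\C^r$ instead. Using orthogonal bases again, we see that the direct images with compact support of $\mathcal K$ and of $\mathcal K|_{\{t<\lambda\}}$ are $\cG[-1]$ and $\cG_{\lambda+\rho}[-1]$. Therefore $H^*_c(\C^r;\cG/\cG_{\lambda+\rho})=0$. Finally, let $\varpi\colon\C^r\to\mathbb T$ be the covering map. Every sheaf $\mathcal Q$ on $\mathbb T$ has a finite Koszul resolution by sums of copies of $\varpi_!\varpi^{-1}\mathcal Q$, so the vanishing descends to $\mathbb T$.
\end{proof}

We now relate critical levels to volumes. Some care is needed, because $\Im u$ may be unbounded.

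\begin{lem}\label{lem:levels}
Consider a sequence of points $u$ and branches $H$ with $dH(u)\to0$. Then $\e(u)$ is an approximate solution, and $H(u)-\Vol(\e(u))/2\pi\to0$.
\end{lem}
\begin{proof}
Write $z_i=\e(u_i)$. The branch $H$ is the real part of a holomorphic function with gradient $2\pi\ii\omega$, where
\begin{align*}
\omega=Qu-\nu/2-v,\qquad \e(v_i)=1-z_i\quad(i\le n),\qquad v_i\in\Z\quad(i>n).
\end{align*}
Since $\omega\to0$, the first assertion holds. The function $g$ is linear in $\Im u$, so (\ref{eq:UD}) gives
\begin{align*}
H=\Vol(z)/2\pi-2\pi\Im u\cdot\Re\omega.
\end{align*}

It suffices to show that $\Im u\cdot\Re\omega\to0$ along some subsequence of any given subsequence. Replacing $(u,v)$ by $(u+l,v+Ql)$ with $l\in\Z^r$, we may assume that $\Re u\to\alpha$ and $\Re v\to\beta$, and that each $z_i$ converges in $\C\cup\{\infty\}$. Then $Q\alpha-\nu/2=\beta$. Since $Q$ is symmetric and $Q\Im u=\Im v+o(1)$, we get
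\begin{align*}
\Im u\cdot\Re\omega=\sum_i\big(\Im v_i\,(\Re u_i-\alpha_i)-\Im u_i\,(\Re v_i-\beta_i)\big)+o(1).
\end{align*}
The terms with $i>n$ are eventually zero. Let $i\le n$. If the limit of $z_i$ is not $0$, $1$ or $\infty$, the term tends to $0$. If $z_i\to0$, then $\Im v_i\to0$ and $\Re v_i-\beta_i=O(|z_i|)$, while $\Im u_i=-\log|z_i|/2\pi$, so the term tends to $0$. The case $z_i\to1$ is symmetric. If $z_i\to\infty$, then $(v_i-\beta_i)-(u_i-\alpha_i)=O(1/|z_i|)$, so the term is $O(\log|z_i|/|z_i|)$.
\end{proof}

\subsection{The geometric saddle point}
\begin{proof}[Proof of Proposition \ref{prop:key}]
\textbf{The cohomology is one-dimensional.}
Near $u^0$ the branches are $H_k=\Re\Phi-2\pi k\cdot\Im u$ with $k\in\Z^r$, and $H_k$ is the height of $X^k$. Choose a ball $B_0$ around $u^0$ so small that $|dH_0|<\pi$ on its closure and $dH_0$ vanishes there only at $u^0$. Shrinking $\Gamma$ changes the integral by an admissible error, so we may assume that $\Gamma\subset B_0$.

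Let $\rho=\varepsilon\rho_0$, where $\rho_0\colon\mathbb T\to[0,1]$ is smooth, is supported in $B_0$ and equals $1$ near $u^0$. Put $\lambda=\lambda_0-\varepsilon/2$. For small $\varepsilon>0$ the following statements hold.
\begin{enumerate}
\item For $0\le t\le1$, the only critical point in $\overline{B_0}$ of a function $H_k-t\rho$ is $u^0$, with $k=0$.
\item $H_0<\lambda$ on $\partial\Gamma$.
\item Every approximate solution outside $\e(B_0)$ has $\limsup\Vol(z)<2\pi\lambda$.
\end{enumerate}
Statement (3) follows from dominance by a diagonal argument, and this is the only use of dominance. Since $(H_0-\rho)(u^0)<\lambda$, statements (1), (3) and Lemma \ref{lem:levels} show that there is no critical level for $\rho$ in $[\lambda,\infty)$. By Proposition \ref{prop:morse},
\begin{align*}
H^*_c(\mathbb T;\cG/\cG_\lambda)=H^*_c(\mathbb T;\cG_{\lambda+\rho}/\cG_\lambda).
\end{align*}

Over $B_0$, each element of a stalk of $\cG$ is a Laurent polynomial modulo elements of arbitrarily small height, and the monomials are orthogonal. Hence
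\begin{align*}
\cG_{\lambda+\rho}/\cG_\lambda=\bigoplus_k\C_{O_{k,1}\setminus O_{k,0}},\qquad O_{k,t}=\{u\in B_0\mid H_k-t\rho<\lambda\}.
\end{align*}
By Poincar\'e duality, the $k$-th summand has cohomology $H_{2r-*}(O_{k,1},O_{k,0})$. For $k\ne0$ this vanishes, because $O_{k,t}$ increases by a compactly supported isotopy. For $k=0$, the boundary of $O_{0,t}$ crosses a single non-degenerate critical point, which has index $r$. Thus $H^r_c(\mathbb T;\cG/\cG_\lambda)$ is one-dimensional.

By (2), $\Gamma$ defines a class in $H_r(B_0,O_{0,0})=H^r_c(B_0\setminus O_{0,0})$. The section $1$ of $\cG$ gives a map $\C_{B_0\setminus O_{0,0}}\to\cG/\cG_\lambda$, which sends it to a class $[\Gamma]\in H^r_c(\mathbb T;\cG/\cG_\lambda)$. Representing $\Gamma$ by its Thom form, we find
\begin{align*}
\mathrm{per}[\Gamma]=\pm\int_\Gamma1^\flat\,du=\pm\int_\Gamma\sum_mF(m,u)\,du .
\end{align*}
In view of Lemma \ref{lem:per}, it remains to show that $\sigma=\pm S(\tilde q,\tilde\theta)[\Gamma]$.

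\textbf{The constant term.}
Let $\mathbb A=\Re u^0+\ii\R^r$, which is a closed submanifold of $\mathbb T$. On $\mathbb A$ the function $g$ is linear. For $i\le n$ we have $\Im\e(u_i)>0$ on $\mathbb A$, so that
\begin{align*}
\frac{\partial^2U}{\partial(\Im u_i)^2}=2\pi\Im\frac{\e(u_i)}{1-\e(u_i)}>0 .
\end{align*}
Hence $\Re\Phi$ is convex on $\mathbb A$. Since $u^0$ is a critical point,
\begin{align}\label{eq:convex}
\Re\Phi\ge\lambda_0\quad\text{on }\mathbb A .
\end{align}

Define a map of sheaves $\cG|_{\mathbb A}\to\C_{\mathbb A}$ by taking the constant term in each $X_i$. We use the expansion at $0$ where $\Im u_i\ge0$, and the expansion at $\infty$ where $\Im u_i\le0$. The two rules agree at $\Im u_i=0$, because $L_i(\Re u_i^0)=\C[X^{\pm1}]$. If $f_i$ has a non-zero constant term, then $h_i(u_i,f_i)\ge U_i(u_i)$. By (\ref{eq:convex}), our map therefore vanishes on $\cG_\lambda$, and it induces a linear form
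\begin{align*}
\mathrm{ct}\colon H^r_c(\mathbb T;\cG/\cG_\lambda)\to H^r_c(\mathbb A;\C)=\C .
\end{align*}

The number $\mathrm{ct}[\Gamma]$ is the intersection number of $\Gamma$ and $\mathbb A$. By (\ref{eq:convex}) they meet only at $u^0$. They are transverse there, since the Hessian of $\Re\Phi$ is negative definite along $\Gamma$ and non-negative along $\mathbb A$. So $\mathrm{ct}[\Gamma]=\pm1$.

To compute $\mathrm{ct}(\sigma)$, note that $\mathcal C|_{\mathbb A}$ is an external product of complexes on lines. On the $i$-th line, $\widehat\cG^i/\cG^i$ is supported at the real point. The connecting map, followed by the constant term, sends the class of $f\in(X^s-y_i)^{-1}\C[X^{\pm1}]$ to the jump of the constant term of $f$ across that point. Up to sign, this jump is the sum of the residues of $f\,dX/X$ on $\C^*$. By the K\"unneth formula,
\begin{align*}
\mathrm{ct}(\sigma)=\pm\sum_{l\in(\Z/s)^r}\varphi(\tilde q^{\,l}\tilde\theta)=\pm S(\tilde q,\tilde\theta).
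\end{align*}
As the cohomology is one-dimensional, $\sigma=\pm S(\tilde q,\tilde\theta)[\Gamma]$.
\end{proof}

\section{Properties}\label{sec:pr}
\subsection{Volume conjecture}
\begin{cor}
Let $(Q,w)$ be a dominant Nahm datum of a geometric triangulation of $M$. For every solution $y$ of (\ref{eq:nahm}),
\begin{align*}
J(-1/N;y)=\Big|\frac{y^\nu w^\nu}{\Delta}\Big|^{1/2}e^{N\Vol(M)/2\pi}\,(1+O(1/N)).
\end{align*}
In particular, $\frac{2\pi}{N}\log J(-1/N;y)$ tends to $\Vol(M)$, whatever the volume of $y$ is.
\end{cor}
\begin{proof}
Apply Theorem \ref{mt} with $\gamma=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $x=N$.
\end{proof}

Without dominance, our method still gives an upper bound. Let $V_{\max}$ be the supremum of $\limsup\Vol(z)$ over all approximate solutions.

\begin{prop}
Let $(Q,w)$ be any Nahm datum, and let $\gamma$, $x$, $y$ be as in Theorem \ref{mt}. Then $J(\gamma x;y)=O(e^{\lambda x})$ for every $\lambda>V_{\max}/2\pi$.
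\end{prop}
\begin{proof}
By Lemma \ref{lem:levels} and Proposition \ref{prop:morse} with $\rho=0$, the class $\sigma$ vanishes for every such $\lambda$. Now use Lemma \ref{lem:per} and the formula for $|F(p_0)|$ in the proof of Theorem \ref{mt}.
\end{proof}

\subsection{Dominant triangulations}
We keep the conventions of Section \ref{ssec:geo}.

\begin{prop}\label{prop:ex}
Every Nahm datum of the following geometric triangulations is dominant, so that (\ref{eq:intro}) holds for them.
\begin{enumerate}
\item A triangulation with $n$ tetrahedra such that $\Vol(M)>(n-1)v_3$.
\item A triangulation obtained from a decomposition of $M$ into regular ideal octahedra, by dividing each of them into four tetrahedra around a diagonal.
\end{enumerate}
\end{prop}
\begin{proof}
We check the hypothesis of Proposition \ref{prop:crit}, and we may assume that all the shapes converge in $\C\cup\{\infty\}$. A degenerating tetrahedron has limit volume $0$, which proves (1).

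For (2), consider the four limit shapes at a diagonal. If one of them is not in the open upper half plane, their total volume is at most $3v_3$. This is less than the volume $4D(\ii)=3.6638\ldots$ of the octahedron. Otherwise their product is $1$, so their arguments lie in $(0,\pi)$ and add up to $2\pi$. We have $D(z)\le D(z/|z|)$ for $\Im z>0$, and $D(e^{\ii t})$ is concave on $(0,\pi)$. Hence their total volume is at most $4D(\ii)$. If some tetrahedron degenerates, the first case occurs for at least one octahedron, and the sum of all the volumes is less than $\Vol(M)$.
\end{proof}

\begin{ex}
Condition (1) holds for every triangulation by regular ideal tetrahedra, and so for $4_1$. It holds for the census triangulations of $5_2$ and of the $(-2,3,7)$ pretzel knot, where $n=3$ and $\Vol(M)=2.828\ldots$. It holds for that of $6_1$, where $n=4$ and $\Vol(M)=3.163\ldots$. Condition (2) applies to the Whitehead link, the Borromean rings, and infinitely many fully augmented links \cite{Pu}.
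\end{ex}

\begin{rem}
When shapes degenerate, the holonomy around an edge can tend to a non-trivial parabolic element although the edge equation holds in the limit. An approximate solution therefore need not be close to representations of $\pi_1M$, and volume rigidity does not bound its volume. This is why dominance is a hypothesis. To prove (\ref{eq:intro}) for all cusped manifolds by our method, one would have to show that approximate solutions of this kind make no contribution to $\mathrm{per}(\sigma)$.
\end{rem}

\end{document}
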